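\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dO}{d_\Omega}

\title{The spreading of KPP reactions in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how solutions of KPP equations spread through an arbitrary uniformly smooth domain under Dirichlet, Robin, or Neumann conditions. The region invaded at time $t$ is given, up to an error $O(t^{2/3}\log t)$ in time, by a min--max formula built from local Green's functions. We assume no periodicity, ergodicity, or separation of scales, and the formula extends to general time-independent coefficients. For the logistic reaction in dimension at most six, the solution converges uniformly to the steady state behind this front in every such domain.
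\end{abstract}

\maketitle

\section{Overview and main results}

We study the invasion of a general habitat by a population whose density solves
\begin{equation}\label{eq:main}
\begin{cases}
\partial_t u=\Delta u+f(u)&\text{in }(0,\infty)\times\Omega,\\
\varrho\,\partial_\nu u+(1-\varrho)u=0&\text{on }(0,\infty)\times\partial\Omega,\\
u(0,\cdot)=u_0 .
\end{cases}
\end{equation}
Here $\Omega\subset\R^d$ is open and connected, $f$ is a KPP reaction, and $\varrho\in[0,1]$ interpolates between Dirichlet and Neumann conditions. We find the time at which the population reaches a given point, without any hypothesis on the large-scale structure of $\Omega$.

\subsection*{Motivation.}
Berestycki and Graham \cite{BG} studied the steady states of \eqref{eq:main} as groundwork for its dynamics. Under a spectral condition, they proved that the positive steady state is unique and attracts solutions locally uniformly. Rossi and Tough \cite{RT} have since found the dimensions in which that condition can be dropped.

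Local convergence says nothing about points whose distance from the source grows with time. The description of spreading in general domains with Dirichlet or Robin conditions was left as an open problem in \cite{BG}. It is the subject of this paper.

Two features separate this problem from the classical theory. First, absorption makes parts of the domain uninhabitable. The population can cross them at exponentially low density and reappear on the far side, so the front need not advance by contact. Second, a general domain has no homogenized limit. There is no effective Hamiltonian, and there need not be a spreading speed. We therefore look for a formula for the arrival time itself.

\subsection*{Setup.}
We assume that $f\in\mathcal C^{1,\gamma}$ vanishes at $0$ and $1$, is positive on $(0,1)$ and negative on $(1,\infty)$, and that $r:=f'(0)>0$. In the terminology of \cite{BG}, $f$ is \emph{weak-KPP} if $f(s)\le rs$ on $[0,1]$, and \emph{strong-KPP} if $f(s)/s$ is strictly decreasing on $(0,1]$. All our reactions are weak-KPP. The domain is uniformly $\mathcal C^{2,\gamma}$ in the sense of \cite{BG}.

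Let $\dO$ denote geodesic distance in $\bar\Omega$ and $\B_R(y)$ the geodesic ball. Fix a small $b\in(0,1)$, let $\Omega^\circ$ be the set of points of $\Omega$ at distance at least $2b$ from $\partial\Omega$, and let $\beta(y)$ be the Euclidean ball of radius $b$ about $y\in\Omega^\circ$. If $b$ is small in terms of the smoothness constants, each $x\in\bar\Omega$ lies within geodesic distance $1$ of a point $\hat x\in\Omega^\circ$. Moreover, any $y,z\in\Omega^\circ$ are joined by a curve in $\Omega^\circ$ of length at most $C(1+\dO(y,z))$ that stays within distance $1$ of a shortest path.

We take $0\le u_0\le1$. We assume there are a nonempty closed set $A\subset\Omega^\circ$, the \emph{source}, and constants $c_0,R_0>0$ such that
\[
u_0(x)=0\ \text{ if }\dO(x,A)>R_0,\qquad u(1,\cdot)\ge c_0\ \text{ on }\beta(y)\text{ for all }y\in A.
\]
Every nonzero compactly supported datum qualifies, with $A$ a single point. Front-like data are also allowed.

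The \emph{growth rate} of a geodesic ball $D$ is $\Gamma(D):=r-\lambda(D)$. Here $\lambda(D)$ is the principal eigenvalue of $-\Delta$ in $D$, with the $\varrho$-condition on $\partial\Omega$ and the Dirichlet condition on the rest of the boundary. Adapting a term from \cite{BG}, we call $x\in\Omega^\circ$ \emph{$\eta$-ample} if $\Gamma(\B_{1/\eta}(x))\ge\eta$. These are the points near which the population can sustain itself.

\begin{definition}\label{def:T}
Let $y,z\in\Omega^\circ$ with $\dO(z,y)\le\ell$, and put $D=\B_{2\ell}(y)$. If $E>\Gamma(D)$, let $w$ solve
\[
-\Delta w+(E-r)w=\one_{\beta(z)}\quad\text{in }D
\]
with the boundary conditions above, and set $a_E(z,y):=-\log w(y)$. If $E\le\Gamma(D)$, set $a_E(z,y):=-\infty$.

An \emph{$(N,\ell)$-chain} to $x\in\Omega^\circ$ is a sequence $y_0,\dots,y_k$ in $\Omega^\circ$ with $1\le k\le N$, $y_0\in A$, $y_k=x$, and $\dO(y_{i-1},y_i)\le\ell$ for each $i$. Define
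\begin{equation}\label{eq:formula}
\T_{N,\ell}(x):=\inf_{(N,\ell)\text{-chains}}\ \ \sup_{E_1\ge E_2\ge\dots\ge E_k>0}\ \ \sum_{i=1}^k\frac{a_{E_i}(y_{i-1},y_i)}{E_i},
\end{equation}
with $\inf\emptyset=\infty$. We write $\T_t$ for the choice $N=\lceil t^{2/3}\rceil$, $\ell=t^{1/3}\log t$. For $x\notin\Omega^\circ$ we set $\T_t(x):=\T_t(\hat x)$.
\end{definition}

The formula has a simple reading. A signal that grows like $e^{Et}$ is attenuated by the factor $e^{-a_E}$ on its way from $z$ to $y$, and so is delayed by $a_E/E$. The population selects the best route. Along the route, the rates $E_i$ must exceed the local growth rates and may only decrease. This monotonicity is the sole trace of the nonlinearity.

\subsection*{Results.}
Our main result is that \eqref{eq:formula} gives the arrival time in every domain.

\begin{theorem}\label{thm:main}
For each $\eta>0$ there is $\theta_0>0$, and for each $\theta>0$ a constant $C$, such that the following hold for all $t\ge C$ and all $\eta$-ample $x$.
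\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\T_t(x)\ge t+Ct^{2/3}\log t$, then $u(t,x)\le\theta$.
\item If $\T_t(x)\le t-Ct^{2/3}\log t$, then $u(s,x)\ge\theta_0$ for all $s\ge t$.
\end{enumerate}
The constants depend on $\Omega$ only through its smoothness bounds.
\end{theorem}

Thus, to this accuracy, spreading depends on $f$ only through $f'(0)$, and on $\Omega$ only through linear elliptic problems in balls of radius about $t^{1/3}$. The full form of the result is Theorem~\ref{thm:general} below. It allows a wide range of $N$ and $\ell$, as well as heterogeneous diffusion, drift, and reaction, with a growth coefficient that may change sign. To our knowledge it is new even when $\Omega=\R^d$.

We next describe the state behind the front. Recall from \cite{BG} that a \emph{connected limit} of $\Omega$ is the component at the origin of a limit of translates $\Omega-x_n$ with $x_n\in\Omega$. The generalized principal eigenvalues $\lambda(\Omega^*)$ of the connected limits form the \emph{principal limit spectrum} $\Sigma(\Omega)$. We call \eqref{eq:main} \emph{rigid} if every connected limit $\Omega^*$ has at most one positive bounded steady state, and has none when $\lambda(\Omega^*)\ge r$. We then let $U$ be the positive bounded steady state in $\Omega$, or $U=0$ if there is none. Known results supply rigidity in the main cases of interest.

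\begin{proposition}\label{prop:rigid}
Problem \eqref{eq:main} is rigid in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $f$ is strong-KPP and $r\notin\bar\Sigma(\Omega)$.
\item $d\le6$ and $(f(s)/s)'\le-c<0$ on $(0,1]$, as for $f(s)=s(1-s)$.
\item $\varrho=1$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:profile}
Suppose \eqref{eq:main} is rigid. Then, as $t\to\infty$,
\[
\sup\Big\{\big|u(t,x)-U(x)\one_{\{\T_t(x)<t\}}\big|\ :\ x\in\Omega,\ |\T_t(x)-t|\ge t^{2/3}\log^2t\Big\}\to0 .
\]
Moreover, the transition takes bounded time: for each $\eps>0$ there is $C$ such that, if $u(t,x)\ge\eps$ and $t\ge3$, then $|u(s,x)-U(x)|\le\eps$ for all $s\ge t+C$.
\end{theorem}

For the logistic reaction in dimension $d\le6$, this describes the solution uniformly in space, outside a thin transition zone, with no hypothesis on $\Omega$ beyond uniform smoothness. The proof also shows that invasion is ballistic, however sparse the habitable regions may be.

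\begin{corollary}\label{cor:ballistic}
Suppose \eqref{eq:main} is rigid. For each $\eps>0$ there is $c>0$ such that $|u(t,x)-U(x)|\le\eps$ whenever $t$ is large and $\dO(x,A)\le ct$. In case \textup{(i)} of Proposition~\textup{\ref{prop:rigid}}, $c$ does not depend on $\eps$.
\end{corollary}

We evaluate \eqref{eq:formula} in two settings. In statistically homogeneous domains, including periodic and quasiperiodic ones, it reduces to a formula of Freidlin--G\"artner type. The only condition on the reaction is that the population survive.

\begin{theorem}\label{thm:ergodic}
Let $\Omega$ be a random uniformly smooth domain, with deterministic smoothness bounds, whose law is invariant and ergodic under translations. Suppose that every ball of radius $C$ meets $\Omega$, that $\dO(y,z)\le C(1+|y-z|)$, and that $E_*:=r-\lambda(\Omega)>0$. Let $u_0\not\equiv0$ have compact support.

For $E>E_*$, the Green's function of $-\Delta+E-r$ in $\Omega$ decays like $e^{-\alpha_E(x)+o(|x|)}$ with $\alpha_E$ deterministic. Let
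\[
\W:=\{x\in\R^d:\alpha_E(x)\le E\text{ for all }E>E_*\}.
\]
Almost surely, for all $\eps,\eta\in(0,1)$, $u(t,\cdot)\to0$ uniformly outside $(1+\eps)t\W$, and for large $t$ we have $u(t,x)\ge\theta_0(\eta)$ at every $\eta$-ample $x\in(1-\eps)t\W$. If \eqref{eq:main} is rigid, then $u(t,\cdot)-U\to0$ uniformly in $(1-\eps)t\W$.
\end{theorem}

The second setting shows why both the chain and the monotone rates are needed. Take $\varrho=0$ and a straight cylinder whose cross-section has principal eigenvalue $\mu\ge r$, so that it is uninhabitable. Fix $s_0<\dots<s_n$, and form $\Omega_L$ by enlarging the cylinder with fixed bounded chambers at the positions $Ls_0,\dots,Ls_n$. Let $\Gamma_j>0$ be $r$ minus the principal eigenvalue of the cylinder carrying only the $j$th chamber. Place a fixed initial datum in chamber $0$, and let $x$ be a fixed point of the axis in chamber $n$.

\begin{proposition}\label{prop:chambers}
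Let $\Gamma_j^*:=\max_{j\le i\le n}\Gamma_i$ and
\[
\tau:=\sum_{j=1}^n(s_j-s_{j-1})\frac{\sqrt{\mu-r+\Gamma_j^*}}{\Gamma_j^*}.
\]
As $L\to\infty$, $u(sL,x)\to0$ if $0<s<\tau$, and $u(sL,x)$ stays bounded away from zero if $s>\tau$.
\end{proposition}

So each tube is crossed at a speed set by the best chamber \emph{ahead} of it. With two unequal chambers, the crossing times in the two directions differ at leading order. The heat kernel is symmetric, so no formula that uses only the heat kernel or Green's function between source and target can give the arrival time.

Several questions remain open. We do not know the best possible error for a formula of this kind, and we do not approach logarithmic corrections. When rigidity fails, we locate the front only at ample points. Finally, our estimates use the uniform smoothness of $\Omega$ in an essential way.

\subsection*{Related works.}

\subsubsection*{Particular domains}
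Spreading with an absorbing boundary has been determined in half-spaces \cite{BG0} and cones \cite{LL}. For Neumann conditions, Berestycki, Hamel, and Nadirashvili \cite{BHN} defined directional speeds in general domains. They bounded these speeds, computed them in several geometries, and gave examples in which they are zero or infinite.

\subsubsection*{Periodic and random media}
The variational formula for the speed in periodic media is due to Freidlin and G\"artner \cite{FG}; see also \cite{W}, and \cite{GHR} for general initial supports. Stationary ergodic coefficients in $\R^d$ were treated by Lions and Souganidis \cite{LS}. The rates $\alpha_E$ in Theorem~\ref{thm:ergodic} are analogues of Sznitman's Lyapunov exponents \cite{Sz}.

\subsubsection*{Slowly varying media}
Freidlin \cite{F} described fronts in slowly varying media by an action functional, with a constraint on all partial actions along the path. Evans and Souganidis \cite{ES} and Majda and Souganidis \cite{MS} developed the corresponding Hamilton--Jacobi theory. The timed chains of Section~\ref{sec:arrival} are a discrete form of Freidlin's constrained paths. Monotone multipliers for such constraints appear in Mallein's work on time-inhomogeneous branching random walks \cite{M}. These results require a separation of scales, which we do not have.

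\subsubsection*{General media}
For general coefficients in $\R^d$, Berestycki and Nadin \cite{BN} obtained inner and outer bounds on the invaded region from generalized principal eigenvalues. Their bounds match in many classes of media, but not in general. Spreading speeds can fail to exist even in one dimension \cite{GGN}. Zlato\v s \cite{Z} showed that, under a uniform hair-trigger hypothesis, KPP solutions are governed at leading order by the solutions issued from unit pieces of the datum. Theorem~\ref{thm:general} identifies the leading order for time-independent coefficients.

\subsubsection*{Method}
We first show that the invasion is carried by a single chain of local linear problems. We then remove the time variable by convex duality. The problem is not convex, because local heat kernels need not be log-concave in time. We bound the duality gap with the Shapley--Folkman lemma \cite{St}, in the manner of Aubin and Ekeland \cite{AE}.

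\subsection*{Organization.}
Section~\ref{sec:linear} collects estimates for the linearized equation. We prove the formula in Section~\ref{sec:arrival} and the convergence behind the front in Section~\ref{sec:behind}. Section~\ref{sec:examples} treats the two examples.

\section{Properties of the linearized flow}\label{sec:linear}

In this section and the next, we work with the more general problem
\begin{equation}\label{eq:general}
\partial_tu=\nabla\cdot(\sigma(x)\nabla u)+q(x)\cdot\nabla u+f(x,u),\qquad
\varrho\,\nu\cdot\sigma\nabla u+(1-\varrho)u=0\ \text{ on }\partial\Omega .
\end{equation}
The matrix $\sigma$ is symmetric and uniformly elliptic, and $\sigma$ and $q$ are uniformly $\mathcal C^{1,\gamma}$. The reaction is Lipschitz and satisfies $f(x,1)\le0$ and
\begin{equation}\label{eq:kpp}
r(x)s-Cs^{1+\gamma}\le f(x,s)\le r(x)s\qquad(0\le s\le1),
\end{equation}
where $r$ is uniformly $\mathcal C^\gamma$. Put $\bar r:=1+\sup|r|$ and $\mathcal L:=\nabla\cdot\sigma\nabla+q\cdot\nabla+r$. Constants $c,C$ depend only on these bounds, the smoothness constants, $\varrho$, $b$, $c_0$, and $R_0$. We always take $\ell$ larger than such a constant.

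For a geodesic ball $D$, let $P^D_t$ be the semigroup of $\mathcal L$ in $D$, with the boundary condition of \eqref{eq:general} on $\partial\Omega$ and the Dirichlet condition elsewhere. We omit the superscript for the whole domain. Set
\[
\Gamma(D):=\lim_{t\to\infty}\frac1t\log\|P^D_t1\|_\infty=\inf_{t>0}\frac1t\log\|P^D_t1\|_\infty\le\bar r,
\]
and, for $\dO(z,y)\le\ell$,
\[
e^{-a_E(z,y)}:=\int_0^\infty e^{-Et}P_t^{\B_{2\ell}(y)}\one_{\beta(z)}(y)\,dt .
\]
For \eqref{eq:main} these agree with the earlier definitions, by the spectral theorem. Ample points and $\T_{N,\ell}$ are defined as before.

We use three standard estimates. Each is uniform because $\Omega$ is uniformly smooth. Below, $R_*\ge3$ is a constant and $y,z\in\Omega^\circ$.

\begin{enumerate}[itemsep=1ex]
\item[(H)] Suppose $v\ge0$ solves $\partial_tv=\mathcal Lv+Vv$ with $|V|\le C$, or the adjoint equation, in $(T-3,T+3]\times\B_{R_*}(y)$, with the corresponding boundary condition on $\partial\Omega$. Then
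\[
v+|\nabla v|\le C\inf_{\beta(y)}v(T+3,\cdot)\quad\text{on }[T-1,T+1]\times\B_2(y).
\]
\item[(L)] If $t\ge1$ and $D$ contains the $R_*$-neighborhood of a shortest path from $z$ to $y$, then $P^D_t\one_{\beta(z)}\ge\exp\big(-C(t+\dO(z,y)^2/t)\big)$ on $\beta(y)$.
\item[(S)] $\big(P_t1-P_t^{\B_R(y)}1\big)(y)\le Ce^{Ct-cR}$ for all $t,R>0$.
\end{enumerate}Estimate (H) is the Harnack inequality up to the boundary, combined with local gradient estimates \cite{Lb}; see \cite{Sa,HPS} for Dirichlet conditions and \cite{Hu} for the others. It applies to $u$, since $f(x,u)/u$ is bounded. Where a solution has zero initial data, we extend it by zero to negative times. Estimate (L) follows by chaining interior Harnack inequalities along a curve in $\Omega^\circ$. Estimate (S) is the usual exit bound, obtained by iterating the bound for unit balls.

Fix a maximal $b$-separated set $Z\subset\Omega^\circ$. The balls $\B_2(z)$ with $z\in Z$ cover $\bar\Omega$, and a geodesic ball of radius $R\ge1$ meets at most $CR^d$ of them.

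For $t\ge1$, define the \emph{gain} from $z$ to $y$ by
\[
g^D_t(z,y):=\log\inf_{\beta(y)}P^D_t\one_{\beta(z)} .
\]
Comparison, the semigroup property, and (S) give
\begin{equation}\label{eq:gain}
g^D_t\le g_t\le\bar rt,\qquad g^D_{s+t}(z,y)\ge g^D_s(z,w)+g^D_t(w,y),\qquad g_t(z,y)\le Ct-c\,\dO(z,y).
\end{equation}

Our first lemma says that the growth rate of a ball can be realized at its center, at a cost proportional to the radius.

\begin{lemma}\label{lem:wait}
Let $y\in\Omega^\circ$, $R\ge1$, and $D\supset\B_{R+2R_*}(y)$. Then, for all $t\ge0$,
\[
g^D_{t+2R+6}(y,y)\ge\Gamma(\B_R(y))\,t-CR .
\]
\end{lemma}

\begin{proof}
For $t\le3$ this follows from (L). Let $t>3$ and write $\Gamma=\Gamma(\B_R(y))$. There is $x\in\B_R(y)$ with $P_t^{\B_R(y)}1(x)\ge\frac12e^{\Gamma t}$. Hence some $z\in Z\cap\B_{R+2}(y)$ satisfies
\[
P^D_t\one_{\B_2(z)}(x)\ge cR^{-d}e^{\Gamma t}.
\]
Applying (H) to the kernel of $P^D$ in each variable, we get $g^D_{t+6}(z,\hat x)\ge\Gamma t-CR$. By (L), both $g^D_R(y,z)$ and $g^D_R(\hat x,y)$ are at least $-CR$. Now use \eqref{eq:gain}.
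\end{proof}

Next we compare $a_E$ with the Legendre transform of the gain.

\begin{lemma}\label{lem:laplace}
Let $\dO(z,y)\le\ell$, $D=\B_{2\ell}(y)$, and $I(E):=\inf_{t\ge1}\big(Et-g^D_t(z,y)\big)$. Then, for $E'>E>0$,
\begin{align}
a_E(z,y)&\le I(E)+2E+C,\label{eq:a-upper}\\
a_{E'}(z,y)&\ge I(E)-3E-\log\frac{C}{E'-E},\label{eq:a-lower}\\
g^D_t(z,y)&\le\Gamma(D)\,t+C\ell\qquad\text{for all }t\ge1.\label{eq:g-upper}
\end{align}
Moreover, $I(E)=a_E(z,y)=-\infty$ if $E<\Gamma(\B_\ell(y))$.
\end{lemma}

\begin{proof}
By \eqref{eq:gain} and (L), $P^D_s\one_{\beta(z)}(y)\ge c\exp g^D_t(z,y)$ for $s\in[t+1,t+2]$. Integrating over this interval gives \eqref{eq:a-upper}.

We also have
\begin{equation}\label{eq:point}
P^D_s\one_{\beta(z)}(y)\le C\exp g^D_{s+3}(z,y)\qquad(s\ge0).
\end{equation}
This follows from (H) unless $s<3$ and $\dO(z,y)\le R_*+1$. In that case the left side is bounded, and the right side is bounded below by (L). Hence
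\[
e^{-a_{E'}(z,y)}\le Ce^{3E-I(E)}\int_0^\infty e^{-(E'-E)s}\,ds,
\]
which is \eqref{eq:a-lower}.

By superadditivity, $ng^D_s(y,y)\le\log\|P^D_{ns}1\|_\infty$ for all $n\in\mathbb N$, so $g^D_s(y,y)\le\Gamma(D)s$. Therefore
\[
g^D_t(z,y)+g^D_\ell(y,z)\le g^D_{t+\ell}(y,y)\le\Gamma(D)t+\bar r\ell,
\]
and (L) gives \eqref{eq:g-upper}.

Finally, Lemma~\ref{lem:wait} with $R=\ell$, preceded by a step from $z$ to $y$, shows that $g^D_t(z,y)\ge\Gamma(\B_\ell(y))t-C\ell$ for large $t$. This and \eqref{eq:a-upper} give the last claim.
\end{proof}

\section{The arrival time}\label{sec:arrival}

We now prove the full form of our main result.

\begin{theorem}\label{thm:general}
Let $u$ solve \eqref{eq:general}. For each $\eta\in(0,1)$ there is $\theta_0>0$, and for each $\theta>0$ a constant $C$, with the following property. Suppose
\[
t\ge C,\qquad C\log t\le\ell\le t,\qquad Ct/\ell\le N\le t,
\]
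and put $\mathcal E:=C\big(N\log t+\sqrt{t\ell}\,\big)$. Then, for every $\eta$-ample $x$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item if $u(t,x)\ge\theta$, then $\T_{N,\ell}(x)\le t+\mathcal E$;
\item if $\T_{N,\ell}(x)\le t-\mathcal E$, then $u(s,x)\ge\theta_0$ for all $s\ge t$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is the case $N=\lceil t^{2/3}\rceil$, $\ell=t^{1/3}\log t$. We may assume $\ell\ge1/\eta$. By the last claim of Lemma~\ref{lem:laplace}, the sum in \eqref{eq:formula} is then $-\infty$ unless
\begin{equation}\label{eq:Ek}
E_k\ge\eta .
\end{equation}

\subsection{Growth along a chain}
Write $m(t,y):=\inf_{\beta(y)}u(t,\cdot)$. A \emph{timed chain} consists of points $y_0\in A$ and $y_1,\dots,y_k\in\Omega^\circ$, durations $t_i\ge1$, and numbers $h_i\le g_{t_i}(y_{i-1},y_i)$, which we also call gains. Its \emph{terminal sums} are
\[
S_j:=\sum_{i>j}h_i\qquad(0\le j<k).
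\]
Because the population saturates, an early surplus cannot pay for a later loss. The smallest terminal sum therefore controls the density at the end of the chain.

\begin{lemma}\label{lem:chain}
For $y,z\in\Omega^\circ$, $s\ge0$, and $t\ge1$,
\begin{equation}\label{eq:step}
m(s+t,y)\ge c\,e^{g_t(z,y)}\min\{m(s,z),e^{-2\bar rt}\}.
\end{equation}
Consequently, if a timed chain has all durations at most $\Lambda$ and all terminal sums at least $-H$, then
\[
m\Big(1+\sum_it_i,\,y_k\Big)\ge\exp\big(-H-C(\Lambda+k)\big).
\]
\end{lemma}

\begin{proof}
Let $\delta$ be the minimum in \eqref{eq:step}. For $0\le t'\le t$ we have $\delta P_{t'}\one_{\beta(z)}\le e^{-\bar rt}$. By \eqref{eq:kpp}, the function
\[
\delta\exp\big(-Ce^{-\gamma\bar rt}t'\big)P_{t'}\one_{\beta(z)}
\]
is a subsolution of \eqref{eq:general} on this interval. It starts below $u(s,\cdot)$, and $te^{-\gamma\bar rt}$ is bounded, so \eqref{eq:step} follows.

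Iterating \eqref{eq:step} from $m(1,y_0)\ge c_0$ bounds the final value below by
\[
\min\{c_0,e^{-2\bar r\Lambda}\}\,\min_{0\le j<k}c^{\,k-j}e^{S_j}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:growth}
Let $x\in\Omega^\circ$, $R\ge1$, and $\Gamma(\B_R(x))\ge\eta>0$. If $m(s,x)\ge e^{-H}$ with $H\ge0$, then
\[
u(t,x)\ge\theta_0(\eta,R)>0\quad\text{for all }t\ge s+2H/\eta+C(\eta,R).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:wait} and \eqref{eq:step}, there is $t_1=t_1(\eta,R)$ such that
\[
m(s'+t_1,x)\ge e^{\eta t_1/2}\min\{m(s',x),e^{-2\bar rt_1}\}\quad\text{for all }s'\ge0 .
\]
Thus $m(s+jt_1,x)\ge e^{-2\bar rt_1}$ for every integer $j\ge2H/(\eta t_1)$. One more use of \eqref{eq:step}, with a duration in $[1,1+t_1]$, covers the intermediate times.
\end{proof}

In the rest of this section, constants may also depend on $\eta$ and $\theta$.

\subsection{Extracting a chain from the solution}
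We trace the population back toward the source, one ball at a time.

\begin{lemma}\label{lem:back}
Let $y\in\Omega^\circ$ with $\dO(y,A)>\ell$, and let $D=\B_{2\ell}(y)$. For each $s>0$ there are an integer $n\in[0,s]$ and a point $z\in Z$ with $\ell/4\le\dO(z,y)\le\ell$ such that
\[
u(s,y)\le C(1+s)\ell^d\,\exp\big(g^D_{n+6}(z,y)\big)\,u(s-n+3,z).
\]
\end{lemma}

\begin{proof}
Write $P^D_t\varphi(y)=\int p(t,w)\varphi(w)\,dw$, so that $p$ solves the adjoint problem. Let $\psi:=\min\{1,(\ell/2-\dO(y,\cdot))_+\}$. Then $\psi u_0=0$, and $\nabla\psi$ is supported in the shell $Y:=\{\ell/2-1\le\dO(y,\cdot)\le\ell/2\}$.

Differentiate $\int\psi\,u(t,\cdot)\,p(s-t,\cdot)$ in $t$, use $f(x,u)\le r(x)u$, and integrate by parts. The terms on $\partial\Omega$ cancel, and every remaining term contains $\nabla\psi$. Integrating over $t\in(0,s)$, we obtain
\[
u(s,y)\le C\int_0^s\!\!\int_Y(u+|\nabla u|)(s-t,w)\,(p+|\nabla p|)(t,w)\,dw\,dt .
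\]
Cover $[0,s]\times Y$ by at most $C(1+s)\ell^d$ cells $[n,n+1]\times\B_2(z)$ with $z\in Z$. Both $u$ and $p$ have zero initial data in $\B_{R_*}(z)$, so (H) applies on every cell. It bounds the first factor by $Cu(s-n+3,z)$, and the second by
\[
C\inf_{\beta(z)}p(n+3,\cdot)\le CP^D_{n+3}\one_{\beta(z)}(y)\le C\exp g^D_{n+6}(z,y).
\]
Choose the cell with the largest contribution.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:general}(a)}]
Start from $(s_0,z_0)=(t,x)$. While $\dO(z_j,A)>\ell$ and $j<N$, apply Lemma~\ref{lem:back} at $(s_j,z_j)$. It gives a point $z_{j+1}$ and a time $s_{j+1}=s_j-n+3>0$. Let $\tilde t_{j+1}=n+6$ be the corresponding duration and $\tilde h_{j+1}$ the corresponding gain. All the times $s_j$ are at most $4t$. Since $u(t,x)\ge\theta$ and $u\le1$, after any number $j$ of steps we have
\begin{equation}\label{eq:partial}
\sum_{i\le j}\tilde h_i\ge\log\theta-Cj\log t,\qquad\sum_{i\le j}\tilde t_i\le t+9j .
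\end{equation}
On the other hand, $\tilde h_i\le C\tilde t_i-c\ell$ by \eqref{eq:gain}. Since $\ell$ is at least a large multiple of $\log t$, it follows that $j\le Ct/\ell$. By our hypothesis on $N$, the procedure stops after fewer than $N$ steps, at a point within distance $\ell$ of $A$.

Join $A$ to that point by one more step of duration $\ell$, whose gain is at least $-C\ell$ by (L), and reverse the order of the indices. We obtain an $(N,\ell)$-chain $y_0,\dots,y_k=x$ with durations $t_i$ and gains $h_i=g^{\B_{2\ell}(y_i)}_{t_i}(y_{i-1},y_i)$. By \eqref{eq:partial},
\[
\sum_it_i\le t+9N+\ell,\qquad S_j\ge-H\ \text{ for all }j,\qquad\text{where }H:=C(N\log t+\ell).
\]
Let $E_1\ge\dots\ge E_k\ge\eta$. Put $M_i=1/E_i$ and $M_0=0$. Summation by parts gives
\[
\sum_i\frac{h_i}{E_i}=\sum_{j=0}^{k-1}(M_{j+1}-M_j)S_j\ge-\frac H\eta .
\]
Hence, by \eqref{eq:a-upper},
\[
\sum_i\frac{a_{E_i}(y_{i-1},y_i)}{E_i}\le\sum_i\Big(t_i+2+\frac C\eta\Big)+\frac H\eta\le t+C(N\log t+\ell).
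\]
In view of \eqref{eq:Ek} and $\ell\le\sqrt{t\ell}$, this proves (a).
\end{proof}

\subsection{Timing a given chain}
The converse is more delicate, because \eqref{eq:formula} contains no durations. We use the Shapley--Folkman lemma \cite{St} in the plane: if $X_1,\dots,X_n\subset\R^2$, then every point of $\sum_i\operatorname{conv}X_i$ can be written as $\sum_ix_i$ with $x_i\in\operatorname{conv}X_i$ for all $i$, and $x_i\in X_i$ for all but at most two indices.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:general}(b)}]
Fix an $(N,\ell)$-chain $y_0,\dots,y_k=x$ for which the supremum in \eqref{eq:formula} is at most $t-\mathcal E+1$. Let $D_i=\B_{2\ell}(y_i)$, and define
\[
X_i:=\big\{\big(s,g^{D_i}_s(y_{i-1},y_i)\big):s\ge1\big\},\qquad I_i(E):=\inf_{(s,h)\in X_i}(Es-h).
\]

\emph{Step 1: duality.} We first claim that, for all $E_1\ge\dots\ge E_k>0$,
\begin{equation}\label{eq:dual}
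\sum_i\frac{I_i(E_i)}{E_i}\le V:=t-\mathcal E+C_1N\log t .
\end{equation}
If $E_k<\eta$, the last term is $-\infty$. Otherwise, apply \eqref{eq:a-lower} with $E_i'=(1+1/t)E_i$ to get
\[
\frac{I_i(E_i)}{E_i}\le\Big(1+\frac1t\Big)\frac{a_{E_i'}(y_{i-1},y_i)}{E_i'}+C\log t .
\]
The rates $E'_i$ are nonincreasing, so summing gives \eqref{eq:dual}. We take the constant in $\mathcal E$ so large that $V+1\le t$.

Next, we claim there are $(t_i,h_i)\in\operatorname{conv}X_i$ with
\begin{equation}\label{eq:mixed}
\sum_it_i<V+1,\qquad S_j=\sum_{i>j}h_i>-1\quad(0\le j<k).
\end{equation}
The attainable vectors $(\sum_it_i,S_0,\dots,S_{k-1})$ form a convex set. Suppose it misses the open convex set described by \eqref{eq:mixed}. A separating hyperplane then provides nonnegative numbers $\xi,\xi_0,\dots,\xi_{k-1}$, not all zero, such that
\[
\sum_i\inf_{(s,h)\in X_i}(\xi s-M_ih)\ge\xi(V+1)+M_k,\qquad\text{where }M_i:=\xi_0+\dots+\xi_{i-1}.
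\]
Since $h\le\bar rs$ on $X_i$, the left side does not decrease when we replace $\xi$ by $\xi+\bar r\delta$ and each $M_i$ by $M_i+\delta$. For small $\delta>0$, the right side exceeds $(\xi+\bar r\delta)V$. The rates $E_i=(\xi+\bar r\delta)/(M_i+\delta)$ are positive and nonincreasing, and they violate \eqref{eq:dual}. This proves the claim.

\emph{Step 2: removing the convex combinations.} Let $\Lambda:=\sqrt{t\ell}\in[\ell,t]$. Greedily partition $\{1,\dots,k\}$ into consecutive blocks of two kinds. A \emph{short} block has total duration at most $\Lambda$. A \emph{long} block is a single index with $t_i>\Lambda$. Any two consecutive blocks have total duration above $\Lambda$, so there are at most $3t/\Lambda$ blocks.

In each short block, apply the Shapley--Folkman lemma. Without changing the total duration or total gain of the block, we may assume that $(t_i,h_i)\in X_i$ for all but two of its indices. Call the remaining indices, and those of the long blocks, \emph{exceptional}. There are at most $6t/\Lambda$ of them. By \eqref{eq:g-upper} and convexity, each satisfies
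\begin{equation}\label{eq:exceptional}
h_i\le\Gamma(D_i)t_i+C\ell .
\end{equation}

We replace each exceptional step as follows. First move from $y_{i-1}$ to $y_i$ in time $\ell$, with gain $-C\ell$. If $\Gamma(D_i)\le0$, do nothing more. If $\Gamma(D_i)>0$, put $n_i=\lceil t_i/\Lambda\rceil$ and wait at $y_i$ for $n_i$ steps. By Lemma~\ref{lem:wait} with $R=2\ell$, each waiting step can be given duration $t_i/n_i+4\ell+6$ and gain $\Gamma(D_i)t_i/n_i-C\ell$.

The result is a true timed chain whose durations are at most $C\Lambda$. It contains at most $Ct/\Lambda$ new steps. By \eqref{eq:exceptional}, the replacements add at most $C\ell t/\Lambda=C\Lambda$ to the total duration, and their losses of gain add up to at most $C\Lambda$.

We check that all its terminal sums are at least $-C\Lambda$. At the ends of blocks, this follows from \eqref{eq:mixed}. A modified short block has duration at most $C\Lambda$, so any initial part of it has gain at most $C\Lambda$. Hence a terminal sum starting inside the block is at least the one starting at its beginning, minus $C\Lambda$. In a modified long block, every step has gain at least $-C\ell$, and there are at most $Ct/\Lambda$ steps. Hence a terminal sum starting inside the block is at least the one starting at its end, minus $C\Lambda$.

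\emph{Step 3: conclusion.} The timed chain has at most $N+C\Lambda$ steps. By Lemma~\ref{lem:chain}, we have $m(s,x)\ge e^{-C(\Lambda+N)}$ at some time $s\le V+C\Lambda$. By Lemma~\ref{lem:growth} with $R=1/\eta$, it follows that $u(s,x)\ge\theta_0$ for all $s\ge V+C(\Lambda+N)$. This last quantity is at most $t$ when the constant in $\mathcal E$ is large enough.
\end{proof}

\section{Convergence behind the front}\label{sec:behind}

We return to \eqref{eq:main}. We use the following results of \cite{BG}.
\begin{itemize}
\item Every sequence $(x_n)$ in $\Omega$ has a subsequence along which there is a uniformly smooth connected limit $\Omega^*$, and $\lambda(\Omega^*)\ge\lambda(\Omega)$. If $\lambda(\Omega^*)<r$, the translates of a positive steady state along this subsequence do not tend to zero.
\item If $\lambda(\Omega)>r$, there is no positive bounded steady state. If $\lambda(\Omega)<r$, there is a minimal one. It lies below the lower limit, as $t\to\infty$, of every nonzero bounded nonnegative solution of the parabolic problem.
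\item If $f$ is strong-KPP and $r\notin\bar\Sigma(\Omega)$, there is at most one positive bounded steady state.
\end{itemize}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:rigid}}]
A diagonal argument shows that $\Sigma(\Omega^*)\subset\Sigma(\Omega)$ for every connected limit. So (i) follows from the results just quoted. In case (iii), $\lambda(\Omega^*)=0$ by \cite{BG}, and $1$ is the only positive bounded steady state by \cite[Corollary~2.8]{R}.

For $\varrho=0$, case (ii) is due to Rossi and Tough \cite{RT}, who note that their result extends to the other boundary conditions. We include a short proof. Put $F(s)=f(s)/s$ and let $v$ be the maximal bounded steady state in $\Omega^*$. Let $w$ be any positive bounded steady state or, if $\lambda(\Omega^*)\ge r$, let $w=0$. In both cases the quadratic form of $-\Delta-F(w)$ is nonnegative. The difference $z=v-w\ge0$ satisfies
\[
-\Delta z-F(w)z=(F(v)-F(w))v\le-cz^2 .
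\]
Testing with $z\psi^6$, where $\psi\ge0$ is a compactly supported cutoff, gives $c\int z^3\psi^6\le9\int z^2\psi^4|\nabla\psi|^2$. By H\"older's inequality, $\int z^3\psi^6\le C\int|\nabla\psi|^6$. When $d\le6$, we can let $\psi\to1$ with $\int_{\R^d}|\nabla\psi|^6\to0$. Hence $w=v$.
\end{proof}

Rigidity makes the local theory uniform in space.

\begin{lemma}\label{lem:uniform}
Suppose \eqref{eq:main} is rigid, and let $\eps>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $u(t,\cdot)\le U+\eps$ for all large $t$.
\item There is $\eta>0$ such that $\hat x$ is $\eta$-ample whenever $U(x)\ge\eps$.
\item For each $\theta>0$ there is $T$ with the following property. If $U(x)\ge\eps$, $t\ge T$, and $u(\cdot,\hat x)\ge\theta$ on $[t-T,t]$, then $u(t,x)\ge U(x)-\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each part we argue by contradiction along a sequence $(x_n)$. We pass to a connected limit $\Omega^*$, and to a limit $U^*$ of $U(x_n+\cdot)$.

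(i) Let $v$ and $v^*$ be the solutions with initial datum $1$ in $\Omega$ and $\Omega^*$. They decrease in time, and $v^*$ converges to the maximal steady state $v^*_\infty$. We claim that $v^*_\infty=U^*$. If $\lambda(\Omega^*)\ge r$, both vanish. Otherwise $\lambda(\Omega)<r$, so $U>0$ and $U^*>0$, and the claim follows from uniqueness. Now if $t_n\to\infty$, then for every $s>0$,
\[
\limsup_n u(t_n,x_n)\le\lim_nv(s,x_n)=v^*(s,0).
\]
Letting $s\to\infty$ gives $\limsup_n\big(u(t_n,x_n)-U(x_n)\big)\le0$.

(ii) Since $U^*(0)\ge\eps$, rigidity gives $\lambda(\Omega^*)<r$. So some compactly supported test function in $\Omega^*$ has Rayleigh quotient below $r$. Transplanting it to $\Omega$, we see that $\hat x_n$ is $\eta$-ample for a fixed $\eta>0$ and all large $n$.

(iii) Suppose the claim fails at $(t_n,x_n)$ with $T=n$. Then a subsequence of $u(t_n+\cdot,x_n+\cdot)$ converges to a solution $u^*$ on $(-\infty,0]\times\Omega^*$ with $u^*(0,0)\le U^*(0)-\eps$. By (H), $u^*\ge c\theta$ on a fixed ball for all negative times. Compare $u^*$ with the solution started at time $-s$ from $c\theta$ times the indicator of this ball, and let $s\to\infty$. Since $U^*$ is the unique positive steady state, we get $u^*(0,0)\ge U^*(0)$, a contradiction.
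\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:profile}}]
Fix $\eps>0$ and let $t$ be large. If $U(x)<\eps$, then $u(t,x)$ and $U(x)$ both lie in $[0,2\eps]$. So assume $U(x)\ge\eps$, in which case $\hat x$ is $\eta$-ample.

If $\T_t(x)\le t-t^{2/3}\log^2t$, take $T$ from Lemma~\ref{lem:uniform}(iii) with $\theta=\theta_0$. Apply Theorem~\ref{thm:general}(b) at time $t-T$, with the values of $N$ and $\ell$ that define $\T_t$. Parts (i) and (iii) of Lemma~\ref{lem:uniform} then give $|u(t,x)-U(x)|\le\eps$.

If $\T_t(x)\ge t+t^{2/3}\log^2t$, apply Theorem~\ref{thm:general}(a) at time $t+3$, with $\theta$ a small multiple of $\eps$. By (H), we get $u(t,x)\le Cu(t+3,\hat x)\le\eps$.

For the last assertion, Lemma~\ref{lem:uniform}(i) again disposes of the case $U(x)<\eps$. Otherwise, $u(t,x)\ge\eps$ gives $m(t+3,\hat x)\ge c\eps$ by (H). We conclude with Lemmas~\ref{lem:growth} and~\ref{lem:uniform}.
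\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:ballistic}}]
We may again assume $U(x)\ge\eps$. Then $\Gamma(\B_R(\hat x))\ge\eta$ for some $R$ and $\eta\le1$ that depend only on $\eps$. Let $s=1+\dO(\hat x,A)$. By (L) and \eqref{eq:step}, $m(1+s,\hat x)\ge e^{-Cs}$. Lemmas~\ref{lem:growth} and~\ref{lem:uniform} now give $|u(t,x)-U(x)|\le\eps$ for all $t\ge Cs/\eta+C(\eps)$.

Suppose $r\notin\bar\Sigma(\Omega)$. The proof of Lemma~\ref{lem:uniform}(ii) then allows us to take $\eta=\min\{1,\frac12\operatorname{dist}(r,\Sigma(\Omega))\}$, with only $R$ depending on $\eps$. The resulting speed is independent of $\eps$.
\end{proof}

\section{Two examples}\label{sec:examples}

For \eqref{eq:main}, the semigroup $P^D_t$ has norm $e^{\Gamma(D)t}$ on $L^2$. Bounding the infimum over $\beta(y)$ by the average, we obtain
\begin{equation}\label{eq:L2}
g^D_t(z,y)\le\Gamma(D)t+C .
\end{equation}
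The same holds in the whole domain, with $r-\lambda(\Omega)$ in place of $\Gamma(D)$.

\subsection{Ergodic domains}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:ergodic}}]
We first construct $\alpha_E$. In this proof, $\hat y$ denotes a nearest point of $\Omega^\circ$ to $y\in\R^d$, chosen in a translation-covariant way. For $E>E_*$, set
\[
J_E(z,y):=\inf_{s\ge1}\big(Es-g_s(\hat z,\hat y)\big).
\]
This field is stationary and subadditive. By (L) and \eqref{eq:L2}, $-C\le J_E(z,y)\le C(1+E)(1+|y-z|)$. For such a field, the subadditive ergodic theorem provides a deterministic, convex, positively homogeneous function $\alpha_E$ such that, almost surely,
\begin{equation}\label{eq:shape}
\sup_{|y|,|z|\le t}\big|J_E(z,y)-\alpha_E(y-z)\big|=o(t);
\end{equation}
see \cite[Chapter~5]{Sz} or \cite{AS}. The map $E\mapsto\alpha_E(x)$ is concave and nondecreasing, and hence continuous. So \eqref{eq:shape} holds for all $E>E_*$ at once. The proofs of \eqref{eq:a-upper} and \eqref{eq:a-lower} apply in the whole domain and identify $\alpha_E$ as the decay rate of the Green's function. By \eqref{eq:gain} and the upper bound on $J_E$, the set $\W$ is a bounded convex neighborhood of the origin.

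By (H), $u(t,x)\le P_tu_0(x)\le C\exp\big(E(t+C)-J_E(0,x)\big)$. By compactness, there are finitely many values of $E$ such that each $x\notin(1+\eps)t\W$ satisfies $\alpha_E(x)\ge(1+\eps/2)Et$ and $\alpha_E(x)\ge c|x|$ for one of them. This gives the convergence to zero.

Now let $x\in(1-\eps)t\W$ be $\eta$-ample. We choose a small $\delta>0$, a large $\bar E$, a small $\delta'>0$, and a large integer $N$, in this order and independently of $t$. We put $\ell=\delta't$ and take $\delta'$ so small that $\mathcal E\le\eps t/2$ for large $t$ in Theorem~\ref{thm:general}. Form a chain from the source to $x$ with intermediate points $y_i=\widehat{(ix/N)}$. Its steps have geodesic length at most $Ct/N\le\ell$. It suffices to show that
\begin{equation}\label{eq:each}
\frac{a_E(y_{i-1},y_i)}E\le\Big(1-\frac\eps2\Big)\frac tN\qquad\text{for all }E>0\text{ and all }i.
\end{equation}

Suppose $E<E_*-\delta$. For some fixed $R$, the event $\Gamma(\B_R(\hat0))>E_*-\delta$ has positive probability. By the ergodic theorem, a ball with this property lies within distance $o(t)$ of $y_i$. So $a_E=-\infty$ by Lemma~\ref{lem:laplace}.

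Suppose $E\ge\bar E$. Use \eqref{eq:a-upper} and (L) with the duration $t/(N\bar E^{1/2})$. This gives $a_E/E\le Ct/(N\bar E^{1/2})+C$, which implies \eqref{eq:each} when $\bar E$ is large.

In the remaining range, let $E'\ge E$ be the smallest number of the form $E_*+j\delta$ with $j\ge1$. The local and global integrals defining $e^{-a_{E'}}$ differ by at most $C_\delta e^{-c_\delta\ell}$. Indeed, (S) controls the times up to a small multiple of $\ell$, and \eqref{eq:point} and \eqref{eq:L2} control the later times. The global integral is at least $\exp(-C\bar Et/N)$, so the difference is negligible when $N$ is large. By monotonicity in $E$, \eqref{eq:a-upper}, and \eqref{eq:shape},
\[
a_E\le a_{E'}\le\frac{\alpha_{E'}(x)}N+o(t)\le(1-\eps)\frac{E't}N+o(t).
\]
Since $E'-E\le2\delta$, this gives \eqref{eq:each} when $\delta$ is small.

Theorem~\ref{thm:general}(b) now yields $u(s,x)\ge\theta_0$ for all $s\ge t$. In the rigid case, we apply this with a slightly smaller $\eps$ and $t$, and conclude with Lemma~\ref{lem:uniform}.
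\end{proof}

\subsection{Chambers joined by tubes}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:chambers}}]
The domains $\Omega_L$ have common smoothness bounds, and $x$ is $\eta$-ample for a fixed $\eta$. We take the source $A$ to be a point of the axis in chamber $0$. By Theorem~\ref{thm:main}, it suffices to show that $\T_t(x)=\tau L+o(L)$ when $t=sL$.

Put $\kappa(E):=\sqrt{\mu-r+E}$. Since $\mu\ge r$, the ratio $\kappa(E)/E$ is decreasing. Call a step \emph{straight} if its ball $\B_{2\ell}(y_i)$ meets no chamber. For a straight step with axial displacement $\zeta$, separation of variables in the heat kernel gives
\begin{equation}\label{eq:tube}
\big|a_E-\kappa(E)|\zeta|\big|\le C(1+E)\log\ell\qquad(E\ge\eta).
\end{equation}

For the upper bound, follow the axis in steps of length $\ell$, with a shorter last step. Each chamber is within $\ell/2$ of some $y_i$, and $\Gamma(\B_\ell(y_i))$ then tends to the growth rate of that chamber. So the sum in \eqref{eq:formula} is $-\infty$ unless $E_i\ge\Gamma_j^*-o(1)$ on all straight steps between chambers $j-1$ and $j$. Only boundedly many steps are not straight, and each contributes at most $C\ell$ by (L) and \eqref{eq:a-upper}. By \eqref{eq:tube} and the monotonicity of $\kappa(E)/E$, we get $\T_t(x)\le\tau L+o(L)$.

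For the lower bound, take any chain and any $\delta>0$. Let $j(i)$ be the smallest index of a chamber that meets the ball of step $i$ or of a later step. The rates $E_i:=\Gamma^*_{j(i)}+\delta$ are nonincreasing, and each exceeds the growth rate of its own ball by at least $\delta$. By \eqref{eq:point} and \eqref{eq:L2}, every step has $a_{E_i}\ge-C_\delta$.

Fix $j\ge1$. After the last step whose ball meets a chamber of index below $j$, the chain must cross the tube to chamber $j$. It does so in straight steps with $j(i)=j$, whose axial displacements total at least $L(s_j-s_{j-1})-C\ell$. These stretches are disjoint for different $j$. By \eqref{eq:tube}, the sum in \eqref{eq:formula} is at least
\[
L\sum_{j=1}^n(s_j-s_{j-1})\frac{\kappa(\Gamma_j^*+\delta)}{\Gamma_j^*+\delta}-C_\delta(N\log\ell+\ell).
\]
Let $L\to\infty$ and then $\delta\to0$.
\end{proof}

\end{document}
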